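\documentclass[11pt]{article}
\usepackage[left=3.2cm,right=3.2cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
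\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\Gi}{G^{\mathrm{int}}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\codim}{codim}

\title{Integral solutions of Picard--Fuchs differential equations\\ at the boundary and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
By a theorem of Bogo, the Picard--Fuchs equations of a genus zero Kobayashi geodesic have an $S$-integral solution at each cusp. We determine exactly which solutions are integral, for every family of abelian varieties over a curve of any genus and for every type of degeneration. More precisely, we compute the differential Galois group of the Picard--Fuchs system over the field of all $S$-integral series. It is an explicit subgroup of the monodromy group, read off from the limit mixed Hodge structure. The same formula holds in any weight if the limit is Hodge--Tate or of abelian type. As applications we find, up to a finite set, the primes in the denominators of the $q$-expansions of modular forms on groups with a modular embedding, and we prove Christol's conjecture on diagonals for Picard--Fuchs equations of weight one.
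\end{abstract}

Ap\'ery's irrationality proofs, and Zagier's search~\cite{Za} for recursions of the same kind, drew attention to linear differential equations having a transcendental solution with integral Taylor coefficients. Bouw and M\"oller~\cite{BM} found such equations with non-arithmetic monodromy, and M\"oller and Zagier~\cite{MZ} explained them through Hilbert modular forms. Bogo~\cite[Theorem~1]{Bo} proved the general statement behind these examples: if an affine Kobayashi geodesic of genus zero has a good model over $\OO_K[S^{-1}]$, then the normalized holomorphic solution of each of its Picard--Fuchs equations at a cusp has coefficients in $\OO_K[S^{-1}]$. For unspecified $S$, the integrality of the invariant periods at a totally degenerate fiber of an abelian scheme also appears in work of Andr\'e~\cite{An89} and Daw--Orr~\cite{DO}.

These results exhibit some integral solutions and do not say whether there are others. The question arises as soon as there are several holomorphic solutions at a singular point. This happens at partial degenerations, and already for products of solutions at a cusp of a Kobayashi geodesic. The general expectation is the following, where \emph{globally bounded} means $S$-integral with positive radius of convergence at every place.

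\begin{conjecture*}[Christol~\cite{Ch90}]
A globally bounded solution of a linear differential equation with polynomial coefficients is the diagonal of a rational function.
\end{conjecture*}

At a non-singular point, integral solutions are expected to be algebraic (Andr\'e--Christol). Lam and Litt~\cite{LL} proved this for families of elliptic curves and for initial conditions given by cycle classes, and Ren~\cite{Re} for K3 surfaces and initial conditions in the Hodge line. Our subject is the singular points, where transcendental integral solutions do exist and have to be separated from the rest.

Let $\cH$ be the $k$-th de Rham cohomology of a smooth projective family over a curve $Y$ defined over $\Qb$, and let $x$ be any point of the compactification of $Y$. The $S$-integral Puiseux series at $x$, for varying $K$ and $S$, form a differential field $\cI$. Let $\Gi$ be the differential Galois group of $\cH$ over $\cI$. It is a subgroup of the connected algebraic monodromy group $G$. A rational function of the solutions and their derivatives is integral exactly when $\Gi$ fixes it, and $\Gi$ governs all algebraic relations among the solutions with coefficients in $\cI$. In Section~\ref{sec:boundary} we define a \emph{boundary group} $G_x\subset G$ from the limit mixed Hodge structure alone. Its Lie algebra is generated by $W_{-1}\Lie G$ and by those irreducible pieces of $\gr^W\Lie G$ of which some Galois conjugate has a component of negative Hodge degree.

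\begin{theorem*}[Theorem~\ref{thm:main}]
Suppose that $k=1$, or that $k$ is arbitrary and the limit at $x$ is Hodge--Tate or of abelian type. Then $\Gi=G_x$.
\end{theorem*}

For $k=1$ there is no hypothesis on the curve, the family or the point. For $k>1$ the hypothesis concerns only the fiber at $x$. For Kobayashi geodesics, the theorem shows that the solutions found in~\cite{Bo} account for all the integrality there is.

\begin{corollary*}[Corollary~\ref{cor:kob}]
Let $Y$ be an affine Kobayashi geodesic of any genus, and let $y_1,\dots,y_g$ be the holomorphic solutions of its Picard--Fuchs equations at a cusp. A rational function of all the solutions and their derivatives is integral at that cusp if and only if it is algebraic over $\Qb(Y)(y_1,y_1',\dots,y_g,y_g')$. At a point which is not a cusp it is integral only if it is algebraic.
\end{corollary*}

The inclusion $\Gi\subset G_x$ comes from Dwork's Frobenius recursion, used as in~\cite{BV}. For the opposite inclusion we show that the Lie algebra of $\Gi$ contains, modulo almost every prime, the negative part of the conjugate filtration of the limit. The relevance of that filtration goes back to Katz~\cite{Ka} and is central in~\cite{LL}. We then show that no smaller algebra than $\Lie G_x$ has this property. Outside the Hodge--Tate case this step needs a Diophantine estimate, proved in the Appendix.

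A first application concerns modular forms. At a cusp of a Kobayashi geodesic, let $Q$ be the usual parameter $q$, rescaled so that algebraic modular functions have algebraic coefficients. In contrast with the $t$-expansions studied in~\cite{Bo}, the $Q$-expansions have denominators. These were examined by M\"oller and Zagier~\cite{MZ} for Teichm\"uller curves in genus two, and the primes occurring in them were determined for triangle groups by Movasati and Shokri~\cite{MS}.

\begin{theorem*}[Theorem~\ref{thm:q}]
Let $F$ be the invariant trace field of an affine Kobayashi geodesic, and let $h$ be a non-constant twisted modular form with algebraic expansion at a cusp. For almost all primes $\fp$, the $Q$-expansion of $h$ is $\fp$-integral if and only if $\fp$ lies over a prime of degree one of $F$.
\end{theorem*}

The second application is Christol's conjecture in weight one.

\begin{theorem*}[Theorem~\ref{thm:diag}]
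A power series solution of a Picard--Fuchs equation of weight one is integral if and only if it is the sum of an algebraic function and of periods over vanishing cycles. In that case it is the diagonal of a rational function in four variables.
\end{theorem*}

For example, the periods of $dX/y$ on the curves $y^2=X(X-t)(X-1)(X-2)(X-3)$ satisfy an irreducible equation of order four, whose holomorphic solutions at $t=0$ form a space of dimension three. The only integral ones are the multiples of
\[
\sum_{n\ge0}\binom{2n}{n}c_n\Bigl(\frac t4\Bigr)^n,\qquad\text{where}\quad\sum_{n\ge0}c_nX^n=\bigl((1-X)(1-\tfrac X2)(1-\tfrac X3)\bigr)^{-1/2}.
\]

All equations in this paper are assumed to come from geometry, so Zagier's conjecture~\cite{Za} on the modularity of integral solutions remains open. We also cannot remove the hypothesis on the limit when $k>1$, and we do not make the set $S$ explicit.

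\section{Integral solutions of Picard--Fuchs differential equations}

\subsection{Picard--Fuchs differential equations at a boundary point}
\subsubsection{The integral Galois group}
Let $X\to Y$ be a smooth projective morphism to a smooth connected curve over $\Qb\subset\C$, and put $\cH=H^k_{\mathrm{dR}}(X/Y)$. Let $x$ be a point of the smooth compactification $\ov Y$, with local parameter $t\in\Qb(Y)$. A Puiseux series in $t$ is \emph{integral} if its coefficients lie in $\OO_K[S^{-1}]$ for some number field $K$ and some finite set $S$ of rational primes. The integral series form a differential field $\cI$, which is algebraically closed by the usual proof of Eisenstein's theorem. It contains $\Qb(Y)$, does not depend on $t$, and does not change when $Y$ is replaced by a finite cover.

After such a replacement we assume that the Zariski closure of the monodromy group is connected and that the family has a semistable model over $\ov Y$. Logarithmic de Rham cohomology extends $\cH$ to a bundle on $\ov Y$ with nilpotent residues and a Hodge filtration $\Fil$ by subbundles~\cite{St}. Let $H$ be the fiber at $x$ and $N$ the residue there. Near $x$ we identify the filtered bundle $\cH$ with $H\otimes\OO$. The horizontal sections are then
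\[
s_v=\Pi(t)\,t^{-N}v\qquad(v\in H),
\]
for a unique $\Pi(t)\in\mathrm{GL}(H)(\Qb[\![t]\!])$ with $\Pi(0)=1$. We use the same notation in every \emph{tensor construction} $E$, that is, every finite sum of spaces $H^{\otimes a}\otimes(H^\vee)^{\otimes b}$.

Let $\cF$ be the field generated over $\Qb(Y)$ by the entries of $\Pi(t)t^{-N}$, and let $G\subset\mathrm{GL}(H)$ be its differential Galois group, with Lie algebra $\fg$. Over $\C$ it is the Zariski closure of the monodromy group, and it is semisimple~\cite{De71}. Define
\[
\Gi=\mathrm{Gal}(\cI\cF/\cI)=\mathrm{Gal}(\cF/\cF\cap\cI)\subset G.
\]
This group is connected, because $\cI$ is algebraically closed. By the Galois correspondence, $\cF\cap\cI$ is its fixed field and $\dim\Gi$ is the transcendence degree of $\cI\cF$ over $\cI$. In particular $s_v$ is integral if and only if $\Gi$ fixes $v$. The automorphisms $\log t\mapsto\log t+c$ show that $N\in\Lie\Gi$.

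\subsubsection{The boundary group}\label{sec:boundary}
Through $v\mapsto s_v$ the space $H_\C$ acquires a rational (Betti) structure. Together with $\Fil$ and the monodromy filtration $W$ of $N$, this is the limit mixed Hodge structure~\cite{Sch,St}. The group $G$ is normal in the generic Mumford--Tate group~\cite{An92}, so $\fg\subset\End H$ is a mixed Hodge substructure.

We fix $\pi\in\End H$ which preserves $\Fil$ and $W$, acts as $a$ on $\Fil^a/\Fil^{a+1}$, and satisfies
\[
[\pi,\fg]\subset\fg,\qquad[\pi,N]=-N.
\]
Deligne's bigrading provides such an operator over $\C$. The conditions are linear equations over $\Qb$, so there is also one over $\Qb$. It is diagonalizable and splits $\Fil$. For a $\pi$-stable subquotient $M$ of a tensor construction we write $M^a$ for the eigenspaces of $\pi$, and we call $a$ the \emph{Hodge degree}.

By the Jacobson--Morozov theorem, the filtration $W$ of $\fg$ is split by the eigenspaces of an element of $\fg$. We choose such a splitting and identify $\fg$ with $\gr^W\fg$. Then $W_0\fg$ is parabolic, with nilradical $\fn=W_{-1}\fg$ and Levi factor $\fl=\gr_0^W\fg$. The $\fl$-module
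\[
\fr=[\fl,\fl]\oplus\bigoplus_{w>0}\gr^W_w\fg
\]
is multiplicity free, since the highest weights of its constituents are distinct roots of $\fg$. We call its irreducible submodules \emph{blocks}. In the Betti structure, $L=\End_\fl(\fr)$ is a product of number fields. It consists of Hodge classes, because the Deligne torus is connected and acts on it by algebra automorphisms. The blocks $\fb_\tau$ are indexed by the homomorphisms $\tau\colon L\to\Qb$, and so are permuted by $\mathrm{Gal}(\Qb/\Q)$.

A block is \emph{active} if one of its Galois conjugates has a non-zero component of negative Hodge degree. Let $\fg_x$ be the subalgebra of $\fg$ generated by $\fn$ and the active blocks.

\begin{lemma}\label{lem:gx}
\begin{enumerate}
\item The algebra $\fg_x$ does not depend on the splitting. It is normalized by $W_0\fg$ and by $\pi$, and it contains $\fg^{<0}$.
\item It is the Lie algebra of a connected group $G_x$, which is the stabilizer of a vector in a tensor construction.
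\item A simple factor of $\fg$ in which the component of $N$ is zero is an active block.
\end{enumerate}
\end{lemma}
\begin{proof}
Two splittings are conjugate under $\exp\fn$, which normalizes $\fg_x$ because $\fn\subset\fg_x$. Clearly $\fl$ normalizes $\fg_x$ too. The derivation $[\pi,\cdot]$ of $\fg$ is inner and preserves the parabolic $W_0\fg$, so it is given by an element of $W_0\fg$. Hence it preserves $\fg_x$, and on $\gr^W\fg$ it preserves each block and kills the center of $\fl$. The graded pieces of $\fg/\fg_x$ are quotients of that center and of inactive blocks, so they have no negative Hodge degree. This proves (1).

The algebra $\fg_x$ is generated by nilpotent elements. It is therefore the Lie algebra of a group generated by unipotent subgroups. Such a group has no characters, and (2) follows from Chevalley's theorem.

A factor as in (3) lies in $\fl$, so it is a block, and the same holds for its Galois conjugates. If it were inactive, their sum would be a polarized variation of Hodge structure of type $(0,0)$ with a monodromy-stable lattice. Its monodromy would be finite, although $G$ acts non-trivially on it.
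\end{proof}

The limit is \emph{Hodge--Tate} if each $\gr^W_wH$ is of type $(w/2,w/2)$. In that case no block is active, and $\fg_x=\fn=\fg^{<0}$.

\subsubsection{Period mapping}
Put $U=\exp\fg^{<0}$. Note that $N\in\fg^{-1}$.

\begin{lemma}\label{lem:period}
One has $\Pi(t)=P(t)u(t)^{-1}$, where $P(t)$ preserves $\Fil$, where $u(t)\in U(\Qb[\![t]\!])$, and $P(0)=u(0)=1$. No non-zero regular function on $U$ vanishes at $t^Nu(t)$.
\end{lemma}
\begin{proof}
In the horizontal frame, the period map is $t^N\Pi(t)^{-1}\Fil$. By normality of $G$ and the theorem of the fixed part~\cite{An92}, it takes values in a single $G(\C)$-orbit $\check D$, which is a flag variety of $G$. The image of the universal cover is stable under monodromy, hence Zariski dense in $\check D$. As $t^N\in G(\C)$, we have $\Pi(t)^{-1}\Fil\in\check D$ for small $t\ne0$, and also for $t=0$ because $\check D$ is closed. The stabilizer of $\Fil$ in $\fg$ is $\fg^{\ge0}$, so $u\mapsto u\Fil$ is an open immersion of $U$ into $\check D$. Define $u(t)$ by $\Pi(t)^{-1}\Fil=u(t)\Fil$, and put $P=\Pi u$. The period map is then $t^Nu(t)\Fil$, and its density gives the last assertion.
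\end{proof}

\subsection{Frobenius and the conjugate filtration}
Choose a Galois number field $K$ and a finite set $S$ such that the semistable family, the point $x$, the parameter $t$, the trivialization of $\cH$ and the eigenspaces of $\pi$ spread out over $\OO_K[S^{-1}]$. We enlarge $K$ and $S$ whenever finitely many new objects are introduced. For a prime $\fp$ of $K$ above $p\notin S$, let $\OO_\fp\subset K_\fp$ be the completions and let $\sigma$ be the Frobenius of $\fp$. A subquotient $M$ of a tensor construction inherits an $\OO_\fp$-lattice $M_\fp$, with reduction $\ov M$. Reduction modulo almost all $\fp$ commutes with any given finite list of operations of linear algebra.

We use the following standard result (\cite[Theorem~6.2]{Fa}; see also~\cite{HK}). For $S$ large enough, the $\fp$-adic completion of $\cH$ is a logarithmic $F$-crystal on the whole of $\ov Y$, and it is strongly divisible with respect to $\Fil$. For the Frobenius lift $t\mapsto t^p$, this means that Frobenius is given by a series
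\[
\Phi(t)=\Psi(t)\,p^\pi,
\]
where the coefficients of $\Psi(t)$ are $\sigma$-linear endomorphisms of $H_\fp$ and $\Psi(0)$ is bijective. The map $s(t)\mapsto\Phi(t)s(t^p)$ preserves horizontal sections. Put $\Phi_0=\Phi(0)$ and $\Psi_0=\Psi(0)$. Applying this map to $s_v$ and comparing the powers of $\log t$ gives $N\Phi_0=p\Phi_0N$ and $\Pi(t)\Phi_0=\Phi(t)\Pi(t^p)$. Equivalently,
\begin{equation}\label{eq:frob}
N\Psi_0=\Psi_0N,\qquad\Pi(t)\,\Psi_0=\Psi(t)\;p^\pi\,\Pi(t^p)\,p^{-\pi}.
\end{equation}

We say that the limit is \emph{of abelian type} if there are an abelian variety $B$ over $\Qb$ and an embedding of rational Hodge structures of $\gr^WH$ into a sum of spaces $H^1(B)^{\otimes a}(b)$ which respects the de Rham $\Qb$-structures and, for almost all $\fp$, the Frobenius. The weight spectral sequence~\cite{St,Mo} expresses $\gr^WH$, with all these structures, through the cohomology of the strata of the fiber at $x$. So the condition holds if these strata have motives of abelian type. \emph{It always holds for $k=1$.} Indeed, $\gr_0^WH$ is then the first cohomology of the dual complex, $N$ identifies $\gr_2^WH$ with $\gr_0^WH(-1)$, and $\gr_1^WH$ is the $H^1$ of an abelian variety.

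By theorems of Deligne, Ogus and Blasius (\cite[Theorem~2.11]{De82}, \cite[Theorem~4.14]{Og}, \cite{Bl}), a rational Hodge endomorphism of a sum of spaces $H^1(B)^{\otimes a}(b)$ is defined over a number field in de Rham cohomology and commutes with almost all Frobenii. If the limit is of abelian type, this applies to $L$ and to Hodge projectors onto the spaces $\gr_w^W\fg$.

\begin{lemma}\label{lem:norm}
For almost all $\fp$, the maps $\Phi_0$ and $\Psi_0$ preserve $W$ and normalize $\fg$. If the limit is of abelian type, then on $\gr^W\fg$ they carry $\fb_\tau$ to $\fb_{\sigma\tau}$. If the limit is Hodge--Tate or of abelian type, they normalize $\fg_x$.
\end{lemma}
\begin{proof}
As $\pi$ preserves $W$, $\fg$, $\fg_x$ and the blocks, it suffices to treat $\Phi_0$. It preserves $W$ because $N\Phi_0=p\Phi_0N$. Frobenius acts on the global horizontal sections of any tensor construction on the $F$-crystal. Since $\ov Y$ is proper, these sections are algebraic, and after inverting $p$ their values at $x$ form the space $E^G\otimes K_\fp$. A reductive group is the stabilizer of its invariant tensors, so $\Phi_0$ normalizes $G$. The statement on blocks holds because $\Phi_0$ is $\sigma$-linear and commutes with $L$. Finally, $\Phi_0$ carries a splitting of $W$ to another one and preserves the set of active blocks, so it normalizes $\fg_x$ by Lemma~\ref{lem:gx}.
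\end{proof}

If $M$ is stable under $\pi$ and $\Phi_0$, its \emph{conjugate filtration} is
\begin{equation}\label{eq:conj}
C_i\ov M=\Psi_0\bigl(\ov M^{\le i}\bigr)=\text{image of }M_\fp\cap p^{-i}\Phi_0M_\fp\text{ in }\ov M.
\end{equation}
The second expression depends only on the lattice and on Frobenius. On $\ov\fg$ one has $[C_i,C_j]\subset C_{i+j}$. Subspaces and quotients of $M$ receive the induced filtrations. For such a space $V$ we put $\deg_\fp V=\sum_ii\dim\gr^C_i\ov V$, which is additive in exact sequences.

\subsection{Two conditions for integrality}

\begin{proposition}\label{prop:suff}
If the limit is Hodge--Tate or of abelian type, then $\Gi\subset G_x$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:gx}(2) it suffices to show that $s_v$ is integral for all $v\in M=E^{G_x}$, where $E$ is any tensor construction. The space $M$ is stable under $\pi$ and $\Psi_0$, and $\fg^{<0}$ kills it. Hence $s_v=\Pi(t)v=P(t)v$. In particular, if $v\in M^a$, then $\Pi(t)v$ has coefficients in $\Fil^aE$.

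Suppose that $\Pi(t)M_\fp$ is $\fp$-integral modulo $t^m$, as is true for $m=1$. For $v\in M_\fp^a$, the vector $p^\pi\Pi(t^p)p^{-\pi}v=p^{\pi-a}\Pi(t^p)v$ is then $\fp$-integral modulo $t^{mp}$. By~\eqref{eq:frob}, so is $\Pi(t)\Psi_0v$. Since $\Psi_0M_\fp=M_\fp$, we may replace $m$ by $mp$, and the result follows by induction.
\end{proof}

The next two results need no hypothesis on the limit.

\begin{lemma}\label{lem:obs}
The group $\Gi$ is the stabilizer of a vector in a tensor construction.
\end{lemma}
\begin{proof}
By Chevalley's theorem it is the stabilizer of a line $\Qb v$. We must show that $s_v$ is integral. Since $N\in\Lie\Gi$ is nilpotent, $Nv=0$ and $s_v=\Pi(t)v$. After scaling $v$, some coordinate $f$ of $s_v$ has $f(0)=1$. The vector $s_v/f$ is fixed by $\Gi$, hence integral.

Iterating~\eqref{eq:frob} shows that the coefficients of $t^m$ in $\Pi(t)^{\pm1}$ have valuation at least $-O(\log m)$. So both series converge on the open $\fp$-adic unit disc, and $s_v$ vanishes nowhere on it. For almost all $\fp$ the vector $s_v/f$ converges there too, so $f$ has no zero in the disc. Its Newton polygon then shows that $f\in1+t\OO_\fp[\![t]\!]$. Thus $f$ is integral, and so is $s_v$.
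\end{proof}

\begin{proposition}\label{prop:nec}
Let $\fs=\Lie\Gi$. Then $C_{-1}\ov\fg\subset\ov\fs$ for almost all $\fp$.
\end{proposition}
\begin{proof}
Let $v\in E$ have stabilizer $\Gi$. For almost all $\fp$ the annihilator of $\ov v$ in $\ov\fg$ is $\ov\fs$, so we must show that $C_{-1}\ov\fg$ kills $\ov v$.

Let $\mathcal M$ be the finite-dimensional space of functions on $U$ spanned by the functions $u\mapsto\ell(u^{-1}e)$, with $\ell\in E^\vee$ and $e\in\ker N\subset E$. Every $m\in\mathcal M$ satisfies $m(t^Nu)=m(u)$. By Lemma~\ref{lem:period}, the map $m\mapsto m(u(t))$ is injective, and it remains so modulo $t^n$ for some $n$. Choose a basis $X_i\in\fg^{-a_i}$ of $\fg^{<0}$, with $a_i\ge1$. The derivative of $m$ at the identity along $X_i$ is then a fixed linear combination of the first $n$ coefficients of $m(u(t))$. We discard the primes at which these combinations, the series $P(t)^{\pm1}$ modulo $t^n$, or the section $s_v$ fail to be integral.

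The vector $e=\Psi_0^{-1}v$ lies in $E_\fp\cap\ker N$. By~\eqref{eq:frob},
\[
s_v=\Psi(t)\cdot p^\pi P(t^p)p^{-\pi}\cdot p^\pi u(t^p)^{-1}p^{-\pi}e .
\]
Because $P$ preserves $\Fil$, the second factor and its inverse are $\fp$-integral modulo $t^{np}$. The same holds for the first factor. Hence $p^\pi u(t)^{-1}p^{-\pi}e$ is $\fp$-integral modulo $t^n$. Its coordinates come from elements of $\mathcal M\otimes K_\fp$, since $p^{-\pi}e\in\ker N$. Differentiating along $X_i$, we find that
\[
p^\pi X_i\,p^{-\pi}e=p^{-a_i}X_ie
\]
is $\fp$-integral. So $X_ie\equiv0$, and $\Psi_0X_i\Psi_0^{-1}v\equiv0$ modulo $\fp$. The elements $\Psi_0X_i\Psi_0^{-1}$ span $C_{-1}\ov\fg$.
\end{proof}

\subsection{The conjugate filtration on average}
For a bounded function $a(\fp)$, the \emph{lower} and \emph{upper mean} are the lower and upper limits, as $R\to\infty$, of
\[
\frac1{[K:\Q]\log R}\sum_{p\le R}\ \sum_{\fp\mid p}a(\fp)\,[K_\fp:\Q_p]\frac{\log p}{p}.
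\]
They do not change when $K$ is enlarged. By Chebotarev's theorem, the indicator function of the primes with a prescribed Frobenius in $\mathrm{Gal}(K/\Q)$ has mean $1/[K:\Q]$.

\begin{proposition}\label{prop:ss}
Suppose that the limit is of abelian type. For every $\Qb$-subspace $V$ of $\gr_w^W\fg$, the lower mean of $\deg_\fp V$ is at least $\frac w2\dim V$.
\end{proposition}
\begin{proof}
Write $H^1=H^1_{\mathrm{dR}}(B)$. The space $\gr_w^W\fg$ is a direct summand, compatibly with Frobenius, of a sum $T$ of spaces $(H^1)^{\otimes a}(b)$ with $a-2b=w$. By~\eqref{eq:conj}, for almost all $\fp$ its conjugate filtration is induced by the tensor filtration attached to the half-dimensional subspace $C_0\ov{H^1}$. Proposition~\ref{prop:cartier} in the Appendix is the required inequality for subspaces of $H^1$. We reduce to it by Kempf's method, as in Totaro's proof~\cite{To} of the tensor product theorem of Faltings and W\"ustholz.

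A basis of $H^1$ with real weights $\mu$ defines a decreasing filtration on $H^1$ and, ignoring the twists, on $T$. Put $m(\mu)=\sum_cc\dim\gr^c_\mu V$, which depends only on the filtration. For a fixed basis, $m$ is the minimum of the linear forms in $\mu$ attached to the non-zero Pl\"ucker coordinates of $V$. It is therefore superadditive and positively homogeneous, and only finitely many such functions occur as the basis varies. So $m(\mu)-\frac12|\mu|^2$ attains its maximum at some filtration $\lambda$. Any filtration $\mu$ has an adapted basis in common with $\lambda$. Comparing $\lambda$ with $\lambda+\varepsilon\mu$ and letting $\varepsilon\to0^+$ gives $m(\mu)\le\langle\lambda,\mu\rangle$.

Apply this to the filtration with weight $\frac12$ on a half-dimensional subspace $C$ and weight $-\frac12$ on the quotient. If the $V_j$ are the proper steps of $\lambda$ and the $c_j>0$ are the gaps between its weights, we get
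\[
\tfrac w2\dim V-\deg_CV\;\le\;\sum_jc_j\bigl(\dim(V_j\cap C)-\tfrac12\dim V_j\bigr).
\]
Here $\deg_C$ is the degree for the tensor filtration with $C_0=C$. Both sides are constructible functions of $C$ on a model of the Grassmannian over $\OO_K[S^{-1}]$. So the inequality also holds modulo almost all $\fp$. For $C=C_0\ov{H^1}$, the right side has upper mean at most zero by Proposition~\ref{prop:cartier}.
\end{proof}

\subsection{Determination of the integral solutions}

\begin{theorem}\label{thm:main}
Let $X\to Y$ be a smooth projective family over a curve defined over $\Qb$, let $\cH=H^k_{\mathrm{dR}}(X/Y)$, and let $x\in\ov Y(\Qb)$. Suppose that $k=1$, or that the limit at $x$ is Hodge--Tate or of abelian type. Then
\[
\Gi=G_x .
\]
Thus an element of $\cF$, or a horizontal section of a tensor construction, is integral at $x$ if and only if it is fixed by $G_x$. The solutions generate a field of transcendence degree $\dim G_x$ over $\cI$.
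\end{theorem}
\begin{proof}
By Proposition~\ref{prop:suff} it remains to show that $\fg_x\subset\fs=\Lie\Gi$. If the limit is Hodge--Tate, then $\fg^{<0}=\fn=\fg_x$ is stable under $\Psi_0$. So $C_{-1}\ov\fg=\ov{\fg_x}$, and Proposition~\ref{prop:nec} concludes the proof.

Now let the limit be of abelian type, which includes the case $k=1$. Since $\pi$ and $\Psi_0$ preserve $W$, Proposition~\ref{prop:nec} gives
\begin{equation}\label{eq:gr}
C_{-1}\,\ov{\gr^W_w\fg}\subset\ov{\gr^W_w\fs}\qquad\text{for all $w$ and almost all $\fp$.}
\end{equation}
By Lemma~\ref{lem:norm}, the conjugate filtration of $\fr$ is the direct sum of the filtrations $C_i\ov{\fb_\tau}=\Psi_0\bigl(\ov{\fb_{\sigma^{-1}\tau}}^{\,\le i}\bigr)$. Consequently, for an active block $\fb$, one has $C_{-1}\ov\fb\ne0$ at almost all primes with a suitable prescribed Frobenius.

\emph{Negative weights.} Let $w<0$, $M=\gr_w^W\fg$ and $V=\gr_w^W\fs$. Hodge symmetry gives $\deg_\fp M=\frac w2\dim M$. By Proposition~\ref{prop:ss}, the upper mean of $\deg_\fp(M/V)$ is at most $\frac w2\dim(M/V)$. On the other hand $\deg_\fp(M/V)\ge0$ by~\eqref{eq:gr}. Hence $V=M$, and so $\fn\subset\fs$.

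\emph{Weight zero.} Let $\fa$ be an active block in $\fl$. It is a simple Lie algebra, and $V=\fa\cap\gr^W_0\fs$ is a subalgebra. Derivations of a simple algebra have trace zero, so $\deg_\fp\fa=0$. By~\eqref{eq:gr} and Proposition~\ref{prop:ss}, the integers $\deg_\fp(\fa/V)$ are non-negative and have mean zero. They must therefore vanish at infinitely many primes for which $C_{-1}\ov\fa\neq0$. At such a prime,
\[
\ov\fa=\ov V+C_0\ov\fa,\qquad0\ne C_{-1}\ov\fa\subset\ov V .
\]
The subalgebra $C_0\ov\fa$ normalizes $C_{-1}\ov\fa$. By the Poincar\'e--Birkhoff--Witt theorem, the ideal generated by $C_{-1}\ov\fa$ equals the $\ov V$-module it generates, and so lies in $\ov V$. Since $\ov\fa$ is simple for almost all $\fp$, we get $V=\fa$. Thus $\fs$ contains the sum $\fm$ of $\fn$ and the active blocks of $\fl$.

\emph{Positive weights.} The quotient $W_0\fg/\fm$ is the sum of the center of $\fl$ and its inactive simple factors. It has Hodge degree zero, because on each of those factors the degrees are non-negative and sum to zero. Hence $\ov{W_0\fg}=\ov\fm+C_0\ov{W_0\fg}$. As before, the $\ov{W_0\fg}$-module generated by $C_{-1}\ov\fg$ equals the $\ov\fm$-module it generates, and so lies in $\ov\fs$.

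Let $\fs'$ be the largest $W_0\fg$-submodule of $\fs$. It is cut out by the conditions that brackets with at most $\dim\fg$ elements of $W_0\fg$ lie in $\fs$, so its formation commutes with reduction modulo almost all $\fp$. Therefore $C_{-1}\ov\fg\subset\ov{\fs'}$, and~\eqref{eq:gr} holds for $\fs'$. Being stable under $\fl$, the space $\fs'$ is graded, and its part of positive weight is a sum of blocks. An active block of positive weight meets this sum modulo infinitely many primes, so it is one of the summands. Hence $\fs$ contains all the generators of $\fg_x$.
\end{proof}

Let now $Y$ be an affine Kobayashi geodesic of any genus, with variation of Hodge structure irreducible over $\Q$. By M\"oller and Viehweg~\cite{MV}, its family of abelian varieties is defined over a number field and has real multiplication by a totally real field $F$. Accordingly $\cH$ is a sum of rank two connections, indexed by the embeddings $\sigma_1,\dots,\sigma_g$ of $F$, of which the first is uniformizing. Passing to a finite cover and discarding repeated summands, we assume that $F$ is the invariant trace field of the uniformizing group. Then $G=\mathrm{SL}_2^g$. At a cusp, the $j$-th Picard--Fuchs equation has solutions $y_j$ and $y_j\tau_j$, where $y_j$ is a Laurent series and
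\[
\tau_j=\log t+z_j(t),\qquad z_j\in t\,\Qb[\![t]\!].
\]

\begin{corollary}\label{cor:kob}
At a cusp one has $\cF\cap\cI=\Qb(Y)(y_1,y_1',\dots,y_g,y_g')$, and $\tau_1,\dots,\tau_g$ are algebraically independent over $\cI$. At every other point, $\cF\cap\cI=\Qb(Y)$.
\end{corollary}
\begin{proof}
The Wronskians are rational, so $\cF$ is generated by the $y_j$, $y_j'$ and $\tau_j$. At a cusp the limit is Hodge--Tate. The group $G_x=\Ga^g$ fixes the $y_j$ and translates the $\tau_j$ independently. At other points $N=0$, and $G_x=G$ by Lemma~\ref{lem:gx}(3).
\end{proof}

\begin{example}
If $g\ge2$, the series $y_1y_2(\tau_1-\tau_2)$ solves the tensor product of the first two equations and contains no logarithm. It is not integral, and it is even transcendental over $\cI$.

For an example in higher weight, take the mirror quintic family at its point of maximal unipotent monodromy. Here $G=\mathrm{Sp}_4$ and $\Gi$ is a maximal unipotent subgroup. The integral elements of $\cF$ therefore form a field of transcendence degree $10-4=6$ over $\Qb(t)$.
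\end{example}

\section{Integrality of $q$-expansions of modular forms}
We keep the notation of Corollary~\ref{cor:kob}, with $x$ a cusp, and put $Q_j=\exp\tau_j=t\exp z_j$. The function $Q=Q_1$ is a constant multiple of the usual parameter $q$ at the cusp. A twisted modular form in the sense of~\cite{MZ} is locally a monomial in the $y_j$ times an algebraic function on $Y$. If its $t$-expansion has algebraic coefficients, it therefore lies in $\cI$. For a prime $\fp$ with Frobenius $\sigma$, define $j'$ by $\sigma_{j'}=\sigma\circ\sigma_j$.

\begin{lemma}\label{lem:dwork}
The series $z_1,\dots,z_g$ are linearly independent. For almost all $\fp$,
\[
z_{j'}(t)-\tfrac1p\,z_j^\sigma(t^p)\in t\,\OO_\fp[\![t]\!]\qquad(j=1,\dots,g).
\]
\end{lemma}
\begin{proof}
A relation $\sum c_jz_j=0$ gives $\sum c_j\tau_j=(\sum c_j)\log t$. If $\sum c_j\ne0$, then $\log t\in\cF$, and the semisimple group $G$ has the quotient $\Ga$, which is absurd. So $\sum c_j\tau_j=0$, and all $c_j$ vanish by Corollary~\ref{cor:kob}.

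Write $N=\sum N_j$ according to the factors of $\fg$. The period map is $\exp(\sum\tau_jN_j)\Fil$, so $u(t)=\exp Z(t)$ with $Z=\sum z_jN_j$. Frobenius commutes with the real multiplication and $\Psi_0$ commutes with $N$. Hence $\Psi_0N_j\Psi_0^{-1}=N_{j'}$. Equation~\eqref{eq:frob} becomes
\[
P(t)\exp\Bigl(-\sum_j\bigl(z_{j'}(t)-\tfrac1pz_j^\sigma(t^p)\bigr)N_{j'}\Bigr)=\Psi(t)\;p^\pi P(t^p)p^{-\pi}\;\Psi_0^{-1}.
\]
If $P$ is $\fp$-integral modulo $t^m$, the right side is $\fp$-integral modulo $t^{mp}$, and it equals $1$ at $t=0$. The left side is its block triangular factorization, so both factors are $\fp$-integral modulo $t^{mp}$. Induction on $m$ finishes the proof.
\end{proof}

\begin{theorem}\label{thm:q}
Let $x$ be a cusp of an affine Kobayashi geodesic with invariant trace field $F$.
\begin{enumerate}
\item Let $a_1,\dots,a_g\in K$. For almost all $\fp$, the series $\prod_j(Q_j/t)^{a_j}$ is $\fp$-integral if and only if $a_{j'}=\sigma(a_j)$ for all $j$. In particular, it is integral if and only if $a_j=\sigma_j(\nu)$ for some $\nu\in F$.
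\item Let $h\in\cI\cap K(\!(t)\!)$ be non-constant, for instance a twisted modular form. For almost all $\fp$, the expansion of $h$ in $Q$ is $\fp$-integral if and only if the prime of $\sigma_1(F)$ below $\fp$ has degree one. In particular, it is integral if and only if the uniformizing group is arithmetic.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $z=\sum a_jz_j$. By the Dieudonn\'e--Dwork lemma, $\exp z$ is $\fp$-integral if and only if $z(t)-\frac1pz^\sigma(t^p)$ is. By Lemma~\ref{lem:dwork}, this means that
\[
\sum_j\bigl(a_{j'}-\sigma(a_j)\bigr)z_j^\sigma(t)\in p\,\OO_\fp[\![t]\!].
\]
The left side depends only on the element $\sigma$ of the finite group $\mathrm{Gal}(K/\Q)$. If it is non-zero, its leading coefficient is a unit at almost all primes. It is zero exactly when all $a_{j'}-\sigma(a_j)$ vanish. This proves the criterion, and the rest of (1) follows from Chebotarev's theorem.

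Taking $(a_j)=(1,0,\dots,0)$, we see that $Q(t)$, or equivalently its inverse $t(Q)$, is $\fp$-integral exactly when $\sigma$ fixes $\sigma_1(F)$ pointwise. Write $h=h_0+c\,r(t)^m$, with $h_0,c$ constant, $cm\neq0$, and $r=t+\cdots\in\cI$. For almost all $\fp$, the $\fp$-integrality of $h(t(Q))$ is equivalent to that of $r(t(Q))$, and hence to that of $t(Q)$. Finally, the uniformizing group is arithmetic exactly when $F=\Q$.
\end{proof}

For the triangle group $\Delta(2,5,\infty)$, the primes in the denominators are thus, up to a finite set, those congruent to $\pm2$ modulo $5$, in agreement with~\cite{MS}. The integral monomials in (1) are the restrictions of the Fourier monomials of the Hilbert modular variety, which are used in~\cite{MZ}.

\section{Diagonals from integral solutions of Picard--Fuchs equations}
In weight one the invariants of the boundary group have a simple description.

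\begin{corollary}\label{cor:one}
Let $k=1$ and $v\in H$. Then $s_v$ is integral if and only if $v\in H^G+\im N$.
\end{corollary}
\begin{proof}
The graded pieces of $\End H$ of positive weight have no negative Hodge degree, so all active blocks lie in $\fl$. The space $\im N=W_0H$ is killed by $\fn$ and is of type $(0,0)$. The kernel of $\fl\to\End(W_0H)$ is thus a rational ideal containing $\fl^{<0}$, and it contains all active blocks. Hence $G_x$ fixes $H^G+\im N$.

Conversely, let $V\subset H$ be a non-trivial irreducible $\fg$-submodule. If $NV\neq0$, the space $V^\fn$ is an irreducible $\fl$-module containing $W_0V=NV$, so the two are equal. If $NV=0$, the component of $N$ is zero in each simple factor of $\fg$ acting non-trivially on $V$. Then $V^{G_x}=0$ by Lemma~\ref{lem:gx}(3). Now apply Theorem~\ref{thm:main}.
\end{proof}

Call an operator in $\Qb(t)[d/dt]$ a \emph{Picard--Fuchs operator of weight one} if its differential module, pulled back to some finite cover $Y$ of an open subset of the line, is a subquotient of some $H^1_{\mathrm{dR}}(X/Y)$.

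\begin{theorem}\label{thm:diag}
For a solution $y\in\Qb[\![t]\!]$ of a Picard--Fuchs operator of weight one, the following are equivalent.
\begin{enumerate}
\item The series $y$ is integral.
\item It is the sum of an algebraic function and a linear combination of periods over vanishing cycles at $t=0$ of a semistable family of curves.
\item It is the diagonal of a rational power series in four variables.
\end{enumerate}
In particular, Christol's conjecture holds for these operators.
\end{theorem}
\begin{proof}
Clearly (3) implies (1). Assume (1). By the Lefschetz hyperplane theorem we may take $X\to Y$ to be a semistable family of curves. The solutions of the operator are among the cup products $\langle\omega,s_v\rangle$, for some fixed rational section $\omega$ of $\cH$. The map $v\mapsto\langle\omega,s_v\rangle$ is $G$-equivariant, so it has an equivariant section on its image. Hence $y=\langle\omega,s_v\rangle$ with $v$ fixed by $\Gi$. By Corollary~\ref{cor:one}, $v\in H^G+\im N$. The first summand contributes an algebraic function. By the Picard--Lefschetz formula, the second contributes periods over vanishing cycles. This gives (2).

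The passage from (2) to (3) is the residue computation of Christol~\cite{Ch85}. Let $t_1=t^{1/e}$ be a local parameter on the cover. At a node there are algebraic local coordinates $a,b$ with $ab=t_1$. In these, $\omega$ is represented by $t_1^{-m}h(a,b)\,da/a$, where $h=\sum h_{ij}a^ib^j$ is an algebraic power series. The period over the vanishing cycle, divided by $2\pi i$, is $t_1^{-m}\sum_nh_{nn}t_1^n$. We sum over the nodes with a common large $m$ and add the algebraic term, written as a function of $ab$. This gives $y=t_1^{-m}\sum_nh_{nn}t_1^n$ for a single algebraic series $h$.

So $y$ is the diagonal of $\sum_{i,j\ge0}h_{ei+m,ej+m}\,a^ib^j$. This series is algebraic, being obtained from $h$ by removing the terms of low degree in each variable and averaging over roots of unity. By Denef and Lipshitz~\cite[Theorem~6.2]{DL}, the diagonal of an algebraic power series in two variables is the diagonal of a rational power series in four variables.
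\end{proof}

\section*{Appendix. The rank of the Cartier operator on average}
Let $B$ be an abelian variety over $K$. At a good prime, $C_0\ov{H^1_{\mathrm{dR}}(B)}$ is the kernel of the Cartier operator $\cC$, which takes values in the invariant differentials. The following estimate is a quantitative form of the theorem of D. and G. Chudnovsky and Andr\'e that a differential which is exact modulo almost all primes is exact (see~\cite{An89,Bost}, and~\cite{Ta} for versions with densities). The proof uses an interpolation determinant in the manner of M. Laurent.

\begin{proposition}\label{prop:cartier}
Let $V\subset H^1_{\mathrm{dR}}(B)$ be a subspace of dimension $r$, and let $\rho(\fp)=r-\dim(\ov V\cap C_0)$ be the rank of $\cC$ on $\ov V$. The lower mean of $\rho$ is at least $r/2$.
\end{proposition}
\begin{proof}
If $B=B_1\times B_2$, then $\rho$ is at least the sum of the corresponding functions for $V\cap H^1_{\mathrm{dR}}(B_1)$ and for the projection of $V$ to $H^1_{\mathrm{dR}}(B_2)$. Using isogenies and enlarging $K$, we may thus assume that $B$ is geometrically simple, of dimension $d$, and that $r\ge1$. All constants below depend only on the data fixed in the next paragraph.

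Let $B^\circ\ni0$ be the complement of an ample divisor. Represent a basis of $V$ by closed forms $\eta_1,\dots,\eta_r$ on $B^\circ$. In local coordinates $x=(x_1,\dots,x_d)$ at $0$, put $f_i=\int_0\eta_i\in K[\![x]\!]$. The classes of the $\eta_i$ define an extension $\cG$ of $B$ by $\Ga^r$, equal to $B^\circ\times\mathbb A^r$ over $B^\circ$. They also define a $d$-dimensional analytic subgroup $\cZ$, which near the identity is the graph of $(f_1,\dots,f_r)$. Let $\xi_1,\xi_2,\dots$ be a finite list consisting of generators of $K[B^\circ]$ and the $r$ fiber coordinates. Let $E_D$ be the space of functions on $\cG$ that are polynomials of degree at most $D$ in the $\xi_j$. Then $\dim E_D\gg D^{d+r}$, and restriction to $\cZ$ maps $E_D$ to $K[\![x]\!]$.

\emph{Step 1: a non-zero element of $E_D$ has order $O(D^{1+r/d})$ on $\cZ$.} We use Philippon's zero estimate~\cite[Th\'eor\`eme~2.1]{Ph} at a single point. It says that if the order exceeds $(d+r)T$, then there is a connected algebraic subgroup $\cG'\neq\cG$ with $T^{c}\ll D^{\codim\cG'}$, where $c$ is the codimension of $\Lie\cZ\cap\Lie\cG'$ in $\Lie\cZ$. If $\cG'\subset\Ga^r$, then $c=d$ and the claim follows. Otherwise $\cG'$ maps onto $B$, and $\cG/\cG'$ is a vector group. No non-zero homomorphism $\cG\to\Ga$ vanishes on $\cZ$, since no non-trivial combination of the $\eta_i$ is exact. So $c=\codim\cG'$ and $T\ll D$.

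\emph{Step 2: the map $E_D\to K[\![x]\!]/(x)^T$ is onto for $T=\lfloor c_0D^{1+r/d}\rfloor$ and large $D$, where $c_0>0$ is a constant.} We work over $\C$, in linear coordinates $z$ on $\cZ$. Order the monomials by degree and then lexicographically. The initial exponents of elements of $E_D$ form a set of $\gg D^{d+r}$ points in a cube of side $O(D^{1+r/d})$. So some $\phi\in E_D$ has an initial exponent $\alpha$ all of whose coordinates are $\gg D^{1+r/d}$.

Near the identity, the addition law has the form $\xi_j(z+z')=A_j(z,z')/A_0(z,z')$, with $A_j\in E_{c_1}\otimes E_{c_1}$ and $A_0(0,0)=1$. For $\beta\le\alpha$ coordinatewise, the function
\[
\partial_{z'}^\beta\bigl(A_0(z,z')^D\phi(z+z')\bigr)\big|_{z'=0}
\]
belongs to $E_{c_1D}$ and has initial exponent $\alpha-\beta$. Thus every exponent of degree less than a constant times $D^{1+r/d}$ is initial in $E_{c_1D}$, and the claim follows.

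\emph{Step 3: the determinant.} Let $n=\dim K[\![x]\!]/(x)^T$ and $\Sigma=\sum_{|\beta|<T}|\beta|\asymp nT$. Choose $n$ monomials of degree at most $D$ in the $\xi_j$ whose images form a basis. Let $\Delta\in K^\times$ be the determinant of their Taylor coefficients. A change of local coordinates multiplies $\Delta$ by the power $\Sigma/d$ of the Jacobian at $0$. Multiplying all the functions by a series with constant term $1$ does not change it. If the functions are bounded by $M$ on a polydisc of radii $R_1,\dots,R_d$, Cauchy's inequalities bound the determinant by $M^n\prod_iR_i^{-\Sigma/d}$, with an extra factor $n!$ at archimedean places.

At an archimedean place, the $\xi_j$ are meromorphic on $\Lie B$ and change by constants under translation by periods. So there is a theta function $\vartheta$ with $\vartheta(0)=1$ such that $\vartheta$ and all $\vartheta\xi_j$ are entire and bounded by $\exp O(1+|z|^2)$. Multiplying by $\vartheta^D$ and taking $R_i^2=T/D$ gives
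\begin{equation}\label{eq:arch}
\log|\Delta|\le-\tfrac12\Sigma\log(T/D)+O(\Sigma).
\end{equation}

At each of the finitely many bad primes, the $\xi_j$ converge on some polydisc, which gives the bound $O(\Sigma)$. Let $\fp$ be a good prime, and normalize $|p|_\fp=1/p$. The generators of $K[B^\circ]$ and the forms $df_i$ are $\fp$-integral. So the coefficient of $x^\alpha$ in $f_i$ lies in $p^{-e}\OO_\fp$, where $p^e$ is the largest power of $p$ dividing all coordinates of $\alpha$. In particular $|\Delta|_\fp\le1$ for $p\ge T$. The terms with $e\ge2$ are bounded by $1$ on the polydisc of radius $R_0=p^{-2/p^2}$, and hence $|f_i|\le p$ there. This gives
\[
\log|\Delta|_\fp\le(nD+2\Sigma/p^2)\log p .
\]
The total contribution of the primes $p\le T/D$ is therefore $O(\Sigma)$.

For the remaining primes we adapt the coordinates to $\fp$. Put $\rho=\rho(\fp)$. After an $\OO_\fp$-linear change of basis, $\cC\eta_1,\dots,\cC\eta_\rho$ are independent and $\cC\eta_i=0$ for $i>\rho$. Write the terms of $f_i$ with $e=1$ as $\frac1pg_i(x_1^p,\dots,x_d^p)$. The formula
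\[
\cC\Bigl(\sum_{\alpha,j}a_{\alpha,j}\,x^\alpha\frac{dx_j}{x_j}\Bigr)=\sum_{\alpha,j}a_{p\alpha,j}^{1/p}\,x^\alpha\frac{dx_j}{x_j}
\]
shows that $g_i\equiv0$ for $i>\rho$. It also shows that the linear parts of $g_1,\dots,g_\rho$ are independent modulo $\fp$, because an invariant differential is determined by its value at $0$. There are thus coordinates $z_1,\dots,z_d$ of $\OO_\fp[\![x]\!]$ with $z_i^p\equiv g_i(x_1^p,\dots,x_d^p)$ for $i\le\rho$. Apart from integral terms and terms with $e\ge2$, the series $f_i$ is $z_i^p/p$ for $i\le\rho$ and zero for $i>\rho$. All $\xi_j$ are therefore bounded by $1$ on the polydisc with $|z_i|\le p^{-1/p}$ for $i\le\rho$ and $|z_i|\le R_0$ for $i>\rho$. Hence
\begin{equation}\label{eq:padic}
\log|\Delta|_\fp\le\Bigl(\frac{\rho(\fp)}{dp}+\frac2{p^2}\Bigr)\Sigma\log p .
\end{equation}

\emph{Step 4: the product formula.} Put $\ov\rho(p)=\sum_{\fp\mid p}\rho(\fp)[K_\fp:\Q_p]/[K:\Q]$. From~\eqref{eq:arch} and~\eqref{eq:padic} we obtain
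\[
\sum_{T/D<p<T}\ov\rho(p)\frac{\log p}p\;\ge\;\frac d2\log\frac TD-O(1)=\frac r2\log D-O(1).
\]
Let $\theta=r/(d+r)$, so that $T/D\asymp T^\theta$. By Mertens's theorem, changing the limits of summation by bounded factors changes the sum by $O(1)$. So for all large $R$,
\[
\sum_{R^\theta<p\le R}\ov\rho(p)\frac{\log p}p\;\ge\;\frac r2(1-\theta)\log R-O(1).
\]
Adding these inequalities for $R,R^\theta,R^{\theta^2},\dots$ shows that the sum over all $p\le R$ is at least $\frac r2\log R-O(\log\log R)$.
\end{proof}

\end{document}
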